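\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}
\setlist[enumerate,1]{label=(\roman*)}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Xb}{\overline X}
\newcommand{\Oh}{\widehat\Omega}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\dv}{div}

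\title[Automorphic forms of bounded weight]{Degrees of Subvarieties of Locally Symmetric Varieties\\ and Automorphic Forms of Bounded Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X=\Gamma\backslash\Omega$ be the quotient of a bounded symmetric domain of dimension $n$ by a lattice that is torsion-free and cocompact, or neat and arithmetic. We show that if $\Gamma$ is irreducible, then the cusp forms of any weight $m\ge 18000$ generate the function field of $X$. The bound is independent of the lattice, the domain and the dimension. For compact $X$ this says that $|mK_X|$ is birational.

Without irreducibility, the cusp forms of weight $m\ge 500\log_2(2n)$ have no common zero on $X$ and separate all its points. For the ball, $m\ge 250$ is enough. The proofs rest on lower bounds for the degrees of subvarieties of $X$, which we obtain from Schubert calculus on the compact dual and the Ax--Schanuel theorem.
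\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a bounded symmetric domain of dimension $n$ and let $G$ be the identity component of its automorphism group. Throughout the paper, $\Gamma\subset G$ is a lattice that is either torsion-free and cocompact, or neat and arithmetic, and $X=\Gamma\backslash\Omega$. We fix a smooth projective toroidal compactification $\Xb$ whose boundary $D$ has simple normal crossings. If $X$ is compact, then $\Xb=X$ and $D=0$. Put
\[
L=K_{\Xb}+D,\qquad S_m(\Gamma)=H^0\big(\Xb,K_{\Xb}+(m-1)L\big).
\]
Thus $S_m(\Gamma)$ is the space of cusp forms of weight $m$, where weight one corresponds to the Jacobian determinant.

By a theorem of Lefschetz, theta functions of order three embed a polarized abelian variety, whatever its dimension. Does some fixed weight play a similar role for automorphic forms? For varieties of general type with generically large algebraic fundamental group, a class that contains every compact $X$, Koll\'ar \cite{Kol} showed that $|2K|$ is nonempty and that $|4K|$ contains a pencil. His bound for birationality grows with the dimension. As far as we know, it has remained open whether this growth is necessary, even for locally symmetric varieties. Our main result settles this for irreducible lattices.

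\begin{mainthm}[Theorem \ref{birational}]\label{A}
Suppose that $\Gamma$ is irreducible. For every $m\ge 18000$, the rational map defined by $S_m(\Gamma)$ is birational onto its image. In particular, if $X$ is compact, then $|mK_X|$ is birational for every $m\ge18000$.
\end{mainthm}

A logarithmic weight handles all points of $X$, and reducible lattices as well.

\begin{mainthm}[Theorem \ref{allpoints}]\label{B}
For every $m\ge 500\log_2(2n)$, the forms in $S_m(\Gamma)$ have no common zero on $X$ and define an injective map on $X$.
\end{mainthm}

Both results come from estimates for the volumes of subvarieties. For a subvariety $W\subset X$ of dimension $w$, with closure $\overline W\subset\Xb$, put $\vol(W)=L^w\cdot\overline W$.

\begin{mainthm}[Theorem \ref{volume}]\label{C}
Let $W\subset X$ be an irreducible subvariety of dimension $w\geq1$.
\begin{enumerate}
\item We have $\vol(W)\ge 4^{-w}\,w!$.
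\item Suppose that $\Gamma$ is irreducible, that $\Omega$ is not a ball, and that $W$ lies in no proper special subvariety. If $w\ge2$, then
\[
\vol(W)\ge 8^{-w}\,w!\,(n/w)^{w/12}.
\]
\item If $\Omega$ is a ball, then $\vol(W)\ge(n+1)^{w-1}$.
\end{enumerate}
\end{mainthm}

Products of curves of genus two show that (i) is optimal up to a factor $C^w$. The extra factor $(n/w)^{w/12}$ in (ii) is what removes the logarithm in Theorem \ref{A}.

We have not tried to optimize the constants. We do not know whether the logarithm in Theorem \ref{B} is needed, and we prove nothing about the separation of tangent vectors at special points. The question above also remains open for arbitrary varieties with large fundamental group.

\subsection*{Application I: Hilbert and Siegel modular forms}
In classical language, Theorem \ref{A} has the following consequence.

\begin{maincor}[Corollary \ref{classical}]\label{D}
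Let $N\ge3$ and $m\ge18000$ be integers.
\begin{enumerate}
\item For every totally real field, the ratios of Hilbert cusp forms of full level $N$ and parallel weight $2m$ generate the field of Hilbert modular functions of level $N$.
\item For every $g$, the ratios of Siegel cusp forms of degree $g$, full level $N$ and weight $m(g+1)$ generate the field of Siegel modular functions of level $N$.
\end{enumerate}
\end{maincor}

\subsection*{Application II: ball quotients}
For the ball, the improved volume estimate holds for every subvariety, so no point has to be excluded.

\begin{maincor}[Corollary \ref{ball}]\label{E}
If $\Omega$ is a ball and $m\ge250$, then the forms in $S_m(\Gamma)$ have no common zero on $X$ and define an injective map on $X$. In particular, on every compact complex hyperbolic manifold, $|mK_X|$ is base point free and separates points for $m\ge250$.
\end{maincor}

\subsection*{Previous results and comparison}
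Forms of sufficiently large weight, depending on $\Gamma$, embed $X$ \cite{BB}. The effective results known to us are of the following kinds.
\begin{itemize}
\item General theorems on adjoint bundles give weights that depend only on $n$. Angehrn and Siu \cite{AS} obtained freeness and separation of points with a quadratic bound. For compact $X$, Han's theorem \cite{Han} gives birationality for $m\ge1+\lceil C_0n+3\sqrt{2en}\rceil$, where $C_0=1.776\ldots$. The proof of Fujita's freeness conjecture \cite{OAI} gives freeness for $m\ge n+2$. Theorems \ref{A} and \ref{B} replace these linear bounds by a constant and a logarithm.

\item The general theorems improve when $K_X$ has a root. If a cocompact $\Gamma\subset \mathrm{PU}(n,1)$ lifts to $\mathrm{SU}(n,1)$, then $K_X$ is divisible by $n+1$, and \cite{Han,OAI} already give bounded weights. Corollary \ref{E} needs no lifting. In higher rank, even with a lifting, the weight obtained from the homogeneous roots of $K_X$ grows at least linearly with the rank.

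\item Hwang and To \cite{HT1,HT2} bounded volumes of subvarieties, and hence Seshadri constants, in terms of the injectivity radius. Their results and those of Yeung \cite{Ye} give embeddings by forms of very small weight when the injectivity radius is large. We make no assumption on the injectivity radius.

\item For varieties of general type and maximal Albanese dimension, $|6K|$ is birational by Chen and Hacon \cite{CH}, and $|3K|$ is birational by Jiang, Lahoz and Tirabassi \cite{JLT}. Like the proof of Lefschetz, these arguments twist by $\operatorname{Pic}^0$. An irreducible lattice of higher rank has finite abelianization, so such twists are not available on $X$ or its \'etale covers.
\end{itemize}

\subsection*{Strategy of proof}
To prove Theorem \ref{C}, we expand $c_1^w/w!$ in Schubert classes on the compact dual of $\Omega$. Each Schubert class gives a nonnegative form on $X$. A controlled multiple of this form has an integer integral over every subvariety (Proposition \ref{expansion}). At least one of these integers is positive, and the hook length formula then gives (i). If $W$ is Hodge generic, the Ax--Schanuel theorem shows that all of them are positive (Proposition \ref{positivity}), and adding them up gives (ii). The use of Ax--Schanuel to obtain transversality is familiar from the study of typical intersections \cite{ES,KU,GMST}.

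We then construct isolated log canonical centers. Lowering the dimension of a center one unit at a time, as in \cite{AS}, would give a linear bound. We show instead that the dimension $d$ of a center can be \emph{halved}, at a cost of about $d/\vol(W)^{1/w}$, where $W$ runs over the subvarieties of dimension $w>d/2$ (Proposition \ref{halving}). With the estimate (ii), these costs form a convergent geometric series.

The halving step uses an idea of \cite{OAI}: minimize an exponential sum over bases of sections and valuations, and vary the minimizer in directions tangent to its center. The use of flags to obtain semicontinuity is also from there. We carry out the minimization on a possibly singular log canonical center, so that the cost depends on $d$ and not on $n$. We also turn the minimizer into a new log canonical pair, so that the step can be repeated. No result of \cite{OAI} is assumed.

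\section{Background and notation}\label{background}

We work over $\C$. Subvarieties are closed and irreducible.

\subsection{Locally symmetric varieties}\label{lsv}
If $X$ is compact, then $L$ is ample. Otherwise a multiple of $L$ is the pullback of a very ample bundle on the Baily--Borel compactification \cite{BB,Mum}. In both cases, $(Y,U)=(\Xb,X)$ has the following property.
\begin{equation}\label{star}
\parbox{0.85\textwidth}{$Y$ is a smooth projective variety, $U\subset Y$ is a dense open set, and for some $\ell\ge1$ the system $|\ell L|$ defines a morphism $\varphi$ that embeds $U$ and satisfies $\varphi^{-1}(\varphi(U))=U$.}
\end{equation}

\subsection{The compact dual}
Write $\Omega=G/K$, with base point $o$. The compact dual is $\Oh=G_c/K=G_\C/P$, where $G_c$ is a compact form of the adjoint group $G_\C$. It contains $\Omega$ as an open $G$-orbit. We write $c_1$ for its first Chern class. A class $\sigma\in H^{2k}(\Oh,\R)$ is represented by a unique $G_c$-invariant form. Let $\sigma^\flat$ be the $G$-invariant form on $\Omega$ with the same value at $o$. It descends to $X$.

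\begin{definition}
A class in $H^*(\Oh,\R)$ is \emph{characteristic} if it is the pullback of a class in $H^*(BK,\Z)$ under the map that classifies the $K$-bundle $G_c\to\Oh$.
\end{definition}

Characteristic classes form a ring, which contains the Chern classes of all $G_c$-equivariant vector bundles. The next lemma is a form of the proportionality principle of Hirzebruch and Mumford.

\begin{lemma}\label{integrality}
Let $W\subset X$ be a subvariety of dimension $w$. Then $\int_W(c_1^w)^\flat=\vol(W)$, and $\int_W\sigma^\flat\in\Z$ for every characteristic class $\sigma$ of degree $2w$.
\end{lemma}

\begin{proof}
The invariant connections on $G\to\Omega$ and $G_c\to\Oh$ have opposite curvatures at $o$. Hence $(-1)^w\sigma^\flat$ is the Chern--Weil form of an integral characteristic class of the $K$-bundle $\Gamma\backslash G\to X$. Likewise $c_1^\flat$ is the Chern form of $K_X$. This proves the lemma when $X$ is compact.

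In the other case, the associated $K_\C$-bundle has a canonical extension to $\Xb$, and the induced extension of $K_X$ is $L$ \cite{Mum,Har}. The invariant metrics are good along $D$. This property persists on a log resolution of $(\overline W,D\cap\overline W)$. So the integrals of Chern--Weil forms over $W$ converge and equal the characteristic numbers of the extended bundle \cite{Mum,BKK}.
\end{proof}

\subsection{Special subvarieties}\label{special}
Suppose that $\Gamma$ is irreducible and that $\Omega$ is not a ball. Then $G$ has real rank at least two. By Margulis \cite{Mar}, $\Gamma$ is arithmetic, and $X$ is commensurable with a connected Shimura variety whose adjoint group is $\Q$-simple. The notions and the theorem below are insensitive to commensurability.

There are countably many special subvarieties of $X$. A point or a subvariety is \emph{Hodge generic} if it lies in no proper special subvariety. A weakly special subvariety is the image of $\Omega_1\times\{z\}$, where $\Omega_1\times\Omega_2$ uniformizes a special subvariety and the splitting comes from a splitting over $\Q$ of its adjoint group \cite{Moo}. By $\Q$-simplicity, every proper weakly special subvariety of positive dimension lies in a proper special subvariety.

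\begin{theorem}[{Ax--Schanuel, \cite[Theorem 1.1]{MPT}}]\label{AxS}
Let $\Lambda\subset\Omega\times X$ be the graph of the quotient map. Let $V\subset\Oh\times X$ be an algebraic subvariety and let $T$ be an irreducible analytic component of $V\cap\Lambda$. If $\dim T>\dim V-n$, then the image of $T$ in $X$ lies in a proper weakly special subvariety.
\end{theorem}

\subsection{Singularities of pairs}\label{pairs}
We follow \cite{KM,Laz} for log canonical (lc) and klt pairs and for multiplier ideals $\mathcal J$. We follow \cite{JM} for quasi-monomial valuations. Centers are always closed subvarieties. We will use the following facts about effective divisors and ideals on a smooth variety $Y$.
\begin{enumerate}[label=(\alph*)]
\item \emph{Connectedness} \cite[Theorem 5.48]{KM}. Let $\pi$ be a log resolution of $(Y,\Delta)$, with $\Delta$ an effective $\Q$-divisor, and write $K_{Y'}+B=\pi^*(K_Y+\Delta)$. The union of the components of $B$ with coefficient at least one meets each fiber of $\pi$ in a connected set.
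\item \emph{Semicontinuity} \cite{DK}. In an algebraic family of ideals and points, the log canonical threshold takes finitely many values and is Zariski lower semicontinuous. So failure to be lc is a closed condition.
\item \emph{Summation} \cite{Tak,JoMi}. For nonzero ideals $\fa_1,\dots,\fa_r,\mathfrak b$ and $c,\beta\ge0$,
\[
\mathcal J\big((\fa_1+\dots+\fa_r)^c\,\mathfrak b^\beta\big)=\sum_{\lambda_i\ge0,\ \sum\lambda_i=c}\mathcal J\big(\fa_1^{\lambda_1}\cdots\fa_r^{\lambda_r}\,\mathfrak b^\beta\big).
\]
\end{enumerate}

\begin{definition}
An effective $\Q$-divisor $\Delta$ on $Y$ is \emph{simple at $x$ with center $Z$} in either of two cases. In the first, $(Y,\Delta)$ is klt at $x$ and $Z=Y$. In the second, $(Y,\Delta)$ is lc at $x$, exactly one lc place has a center containing $x$, and $Z$ is that center.
\end{definition}

We recall the standard tie-breaking argument (see \cite{Kaw}).

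\begin{lemma}\label{tiebreak}
Assume \eqref{star}. Let $(Y,\Delta)$ be lc but not klt at $x\in U$, with minimal lc center $Z$ at $x$, and let $\epsilon>0$. There are rational numbers $\delta,c\in(0,\epsilon)$ and an effective $\Theta\sim_\Q cL$ such that $(1-\delta)\Delta+\Theta$ is simple at $x$ with center $Z$.
\end{lemma}

\begin{proof}
By \eqref{star} we can write $L\sim_\Q H+N$, with $H$ ample, $N$ effective and $x\notin\operatorname{Supp}N$. Take a log resolution $\pi$ of $\Delta$ and of the ideal of $Z$, on which an lc place with center $Z$ appears. Let $F_0$ be the divisor cut out by that ideal. For $j\gg0$ there is an effective $\Q$-divisor $F_1$ close to $F_0$, with general coefficients along the normal crossing divisor, such that $j\pi^*H-F_1$ is ample. Add to $F_1$ a general $\Q$-divisor with small coefficients in this ample class, and push forward. This gives $\Theta_0\sim_\Q jH$.

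Consider the lc places $F$ on the resolution whose centers contain $x$. Among them, the ratio $\ord_F(F_1)/\ord_F(\Delta)$ attains its maximum $r$ exactly once, at a place with center $Z$. For small rational $\eta>0$, the divisor $(1-r\eta)\Delta+\eta(\Theta_0+jN)$ has the required properties.
\end{proof}

\section{Schubert classes and volumes of subvarieties}

In this section we prove Theorem \ref{C}. A class in $H^{2k}(\Oh,\R)$ is called \emph{effective} if it is the class of a nonzero effective algebraic cycle. We begin with a computation on the irreducible factors of $\Oh$. For the facts from Schubert calculus and the hook length formulas, see \cite{FP,Mac}.

\begin{proposition}\label{expansion}
Suppose that $\Omega$ is irreducible, and let $1\le k\le n$. Then
\[
c_1^k/k!=\sum_\lambda u_\lambda\tau_\lambda,
\]
where the classes $\tau_\lambda$ are characteristic and effective and $u_\lambda\ge4^{-k}$ for all $\lambda$. If $k\ge2$, then $u_\lambda\ge6^{-k}(n/k)^{k/4}$ for at least one $\lambda$.
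\end{proposition}

\begin{proof}
Let $H$ be the ample generator of $\operatorname{Pic}(\Oh)$. We go through the classification.

\emph{Type I.} Here $\Oh$ is the Grassmannian of $a$-planes in $\C^N$, where $N=a+b$ and $a\le b$. We have $n=ab$, $c_1=NH$ and $K=(\mathrm U(a)\times\mathrm U(b))/\mathrm U(1)$. Let $S$ be the tautological subbundle. The Schubert classes are the Schur polynomials $\sigma_\lambda=s_\lambda(S^*)$, for $\lambda$ in the $a\times b$ rectangle, and
\[
H^k/k!=\sum_{|\lambda|=k}\sigma_\lambda/h_\lambda,
\]
where $h_\lambda$ is the product of the hook lengths of $\lambda$.

We claim that $\tau_\lambda=N\sigma_\lambda$ is characteristic. The action of $K$ on $\PP^{N-1}$ defines a $\PP^{N-1}$-bundle $q$ over $BK$. Scalars act trivially on the bundle $\C^a\otimes\OO(1)$ over $\PP^{N-1}$, so it defines a vector bundle $\mathcal E$ on the total space of $q$. Let $T_q$ be the relative tangent bundle, and consider
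\[
q_*\big(s_\lambda(\mathcal E^*)\,c_{N-1}(T_q)\big)\in H^{2k}(BK,\Z).
\]
Over $\Oh$, the bundle $q$ becomes $\Oh\times\PP^{N-1}$ and $\mathcal E$ becomes $S\boxtimes\OO(1)$. The top Chern class of $\PP^{N-1}$ is $N$ times the class of a point. So the displayed class pulls back to $N\sigma_\lambda$, as claimed.

Thus $u_\lambda=N^{k-1}/h_\lambda$. Let $h$ be the largest hook length of $\lambda$. Since $h<N$ and some hook has length one,
\[
u_\lambda\ge(N/h)^{k-1}\ge1.
\]
If $k\le a^2$, choose $\lambda$ inside the square of side $\lceil\sqrt k\rceil$. Then $h\le3\sqrt k$, while $N\ge2\sqrt n$. If $k>a^2$, choose $\lambda$ inside the $a\times\lceil k/a\rceil$ rectangle. Then $h\le2k/a$, so $N/h\ge n/(2k)$. In both cases $N/h\ge\frac12\sqrt{n/k}$. For $k\ge2$ we get $u_\lambda\ge(N/h)^{k/2}\ge2^{-k/2}(n/k)^{k/4}$.

\emph{Types II and III.} Here $\Oh$ is a connected Grassmannian of isotropic $g$-planes in $\C^{2g}$, and $K=\mathrm U(g)/\{\pm1\}$. The virtual representation $\operatorname{Sym}^2\C^g-\bigwedge^2\C^g$ of $K$ has weights twice those of $\C^g$. Hence $2^ic_i(S^*)$ is characteristic for every $i$.

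In the symplectic case put $s=g$. Then $c_1=(s+1)H$, and the integral cohomology ring is generated by the $c_i(S^*)$. So $\tau_\lambda=2^k\sigma_\lambda$ is characteristic for every Schubert class $\sigma_\lambda$ of codimension $k$. In the orthogonal case put $s=g-1$. Then $c_1=2sH$, the ring is generated by the $c_i(S^*)/2$, and $\tau_\lambda=4^k\sigma_\lambda$ is characteristic.

In both cases $n=s(s+1)/2$, and the Schubert classes are indexed by the strict partitions inside the staircase $(s,s-1,\dots,1)$. By Pieri's rule, the coefficient of $\sigma_\lambda$ in $H^k$ is at least the number of standard shifted tableaux of shape $\lambda$. This number is $k!$ divided by the product of the shifted hook lengths. If $h$ is the largest of these lengths, we obtain
\[
u_\lambda\ge\big(s/(2h)\big)^k.
\]
We always have $h\le2s-1$, so $u_\lambda\ge4^{-k}$. Now choose $\lambda$ inside the smallest staircase with at least $k$ boxes. Its side $s'$ satisfies $s'(s'-1)<2k$, so $h\le2s'-1<\sqrt{8k+1}\le3\sqrt k$. Since $s\ge\sqrt n$, this gives $u_\lambda\ge6^{-k}(n/k)^{k/2}$.

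\emph{Type IV and the exceptional types.} For the quadric, $c_1=nH$ and $2H$ is the class of a $G_c$-equivariant line bundle. For $E_6$ we have $n=16$ and $c_1=12H$, and $3H$ is equivariant. For $E_7$ we have $n=27$ and $c_1=18H$, and $2H$ is equivariant. In each case we use a single class $\tau$, the $k$-th power of this equivariant class. Its coefficient is at least $(n/4)^k/k!\ge4^{-k}(n/k)^k$.
\end{proof}

Next we decide when the integral of an effective class is positive. The first half of the argument is classical integral geometry; compare \cite{Br}.

\begin{proposition}\label{positivity}
Let $W\subset X$ be a subvariety of dimension $w\ge1$ and let $\tau\in H^{2w}(\Oh,\R)$ be effective. Then $\int_W\tau^\flat\ge0$. The inequality is strict if $\Gamma$ is irreducible, $\Omega$ is not a ball, and $W$ is Hodge generic.
\end{proposition}

\begin{proof}
We may assume that $\tau$ is the class of a subvariety $S\subset\Oh$ of codimension $w$. The invariant form representing $\tau$ is the average of the currents $[gS]$ over $g\in G_c$. Its value on a complex $w$-plane $T\subset T_o\Oh$ is therefore a positive multiple of the average of
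\[
\big|T\wedge T_o(gS)\big|^2
\]
over the pairs $(s,g)\in S_{\rm reg}\times G_c$ with $gs=o$. Here each plane is represented by a unit decomposable multivector. This proves nonnegativity.

If the value on $T$ is zero, then $T$ is transverse to none of these planes $T_o(gS)$. The unipotent radical of $P$ acts trivially on $T_o\Oh$, and $K$ is Zariski dense in the Levi factor $K_\C$. So the same conclusion holds for all $g\in G_\C$ with $o\in gS_{\rm reg}$.

Now assume the extra hypotheses, and suppose that $\int_W\tau^\flat=0$. Let $\widetilde W\subset\Omega$ be a lift of a small connected open subset of $W_{\rm reg}$. By the previous paragraph and $G$-invariance, no translate $gS_{\rm reg}$ with $g\in G_\C$ meets $\widetilde W$ transversally at any point. Consider
\[
I=\{(z,g)\in\widetilde W\times G_\C\mid z\in gS_{\rm reg}\}.
\]
This is a complex manifold of dimension $\dim G_\C$, and $I\to\widetilde W$ is a surjective submersion. The differential of $I\to G_\C$ at $(z,g)$ has the nonzero kernel $T_z\widetilde W\cap T_z(gS)$. On the open set where its rank is maximal, the fibers of $I\to G_\C$ thus have positive dimension. Consequently, every point in some nonempty open subset of $\widetilde W$ lies on a positive-dimensional component of $\widetilde W\cap gS$ for some $g$.

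Apply Theorem \ref{AxS} to $V=gS\times W$, which has dimension $n$. The image in $X$ of each such point lies on a proper weakly special subvariety of positive dimension, and hence on a proper special subvariety. By Baire's theorem, one of the countably many proper special subvarieties contains $W$. This is a contradiction.
\end{proof}

\begin{theorem}\label{volume}
Let $W\subset X$ be a subvariety of dimension $w\ge1$.
\begin{enumerate}
\item We have $\vol(W)\ge4^{-w}w!$.
\item If $\Gamma$ is irreducible, $\Omega$ is not a ball, $W$ is Hodge generic and $w\ge2$, then $\vol(W)\ge8^{-w}w!\,(n/w)^{w/12}$.
\item If $\Omega$ is a ball, then $\vol(W)\ge(n+1)^{w-1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Omega_1,\dots,\Omega_r$ be the irreducible factors of $\Omega$, of dimensions $n_1,\dots,n_r$. Then
\[
\frac{c_1^w}{w!}=\sum_{\substack{k_1+\dots+k_r=w\\0\le k_i\le n_i}}\ \prod_{i=1}^r\frac{c_1(\Oh_i)^{k_i}}{k_i!}.
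\]
Expand each factor by Proposition \ref{expansion}. This writes $c_1^w/w!$ as a combination of characteristic effective classes $\tau$, with coefficients at least $4^{-w}$. By Lemma \ref{integrality} and Proposition \ref{positivity}, each $\int_W\tau^\flat$ is a nonnegative integer. One of them is positive, because $\vol(W)>0$. This proves (i). For the ball, $c_1^w=(n+1)^{w-1}\tau$ with $\tau=(n+1)H^w$ characteristic, which proves (iii).

In case (ii), every $\int_W\tau^\flat$ is at least one. Put $b_i(1)=1$, and $b_i(k)=\binom{n_i}k$ for $k\ne1$. Since $\binom{n_i}k\le(en_i/k)^k$ and $6e^{1/4}<8$, the largest coefficient in the expansion of $c_1(\Oh_i)^k/k!$ is at least $8^{-k}b_i(k)^{1/4}$. Hence
\begin{equation}\label{count}
\frac{\vol(W)}{w!}\ge8^{-w}\sum_{(k_i)}\prod_ib_i(k_i)^{1/4}\ge8^{-w}\mathcal N^{1/4},\qquad \mathcal N=\sum_{(k_i)}\prod_ib_i(k_i).
\end{equation}

Divide a set of $n$ elements into blocks of sizes $n_i$, and mark one element in each block. Call a subset \emph{good} if, whenever it meets a block in exactly one element, that element is marked. Then $\mathcal N$ is the number of good subsets of size $w$. Let $j=\lfloor w/2\rfloor$. A subset of size $j$ becomes good when we add the marked elements of the blocks that it meets, and it then has at most $w$ elements. A good proper subset can always be enlarged by one element so as to remain good. So every subset of size $j$ lies in a good subset of size $w$, and
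\[
\mathcal N\ge\binom nj\Big/\binom wj\ge(n/w)^j\ge(n/w)^{w/3}.
\]
Together with \eqref{count}, this proves (ii).
\end{proof}

\section{Halving a log canonical center}

In this section $(Y,U,L)$ is any triple satisfying \eqref{star}. Our aim is the following statement.

\begin{proposition}\label{halving}
Let $\Delta$ be simple at $x\in U$ with center $Z$ of dimension $d\ge1$. Let $t>0$ be a rational number such that
\[
t^w\,L^w\cdot W\ge(11d)^w
\]
for every subvariety $W\subset Z$ through $x$ of dimension $w>d/2$. Then there is an effective $\Theta\sim_\Q tL$ such that $(Y,\Delta+\Theta)$ is lc at $x$ and has an lc center through $x$ of dimension at most $d/2$.
\end{proposition}

We fix $\Delta$, $x$, $Z$ and $t$ until the end of the section.

\subsection{Valuations over the center}
Take a log resolution $\pi\colon Y'\to Y$ of $\Delta$. If $Z\ne Y$, write $K_{Y'}+E+B=\pi^*(K_Y+\Delta)$, where $E$ is the lc place with center $Z$, and put $B_E=B|_E$. If $Z=Y$, put $E=Y'$ and define $B_E$ by $K_E+B_E=\pi^*(K_Y+\Delta)$. We use the same letters on higher resolutions. There is an open neighborhood $Z^\circ$ of $x$ in $Z\cap U$ such that $\Delta$ is simple with center $Z$ at every point of $Z^\circ$. Over $Z^\circ$, the coefficients of $B_E$ are less than one.

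For a quasi-monomial valuation $v$ of $\C(E)$, let $A(v)$ be its log discrepancy with respect to $(E,B_E)$. For $p\in Z^\circ$, let $\Val_p$ be the set of those $v$ whose center on $Z$ contains $p$. We include the trivial valuation. All other $v\in\Val_p$ have $A(v)>0$.

\begin{lemma}\label{inversion}
Let $p\in Z^\circ$, and let $\Theta$ be an effective $\R$-divisor on $Y$ whose support does not contain $Z$. Then $(Y,\Delta+\Theta)$ is lc at $p$ if and only if $v(\Theta)\le A(v)$ for all $v\in\Val_p$. It suffices to test the components of the normal crossing divisor on $E$, on any log resolution of $\Delta+\Theta$. The same holds when $\Theta$ is a positive real multiple of an ideal that does not vanish identically on $Z$.
\end{lemma}

\begin{proof}
This is clear if $Z=Y$. Otherwise, the forward implication is adjunction on a log resolution. Suppose that $(Y,\Delta+\Theta)$ is not lc at $p$. Then neither is $(Y,\Delta+\Theta')$, for some effective rational $\Theta'\le(1-\epsilon)\Theta$ with $\epsilon>0$. By connectedness, some divisor $F\ne E$ on the resolution has log discrepancy at most zero for $\Delta+\Theta'$ and meets $E$ at a point over $p$. Its log discrepancy for $\Delta$ is positive, so its log discrepancy for $\Delta+\Theta$ is negative. A component of $F\cap E$ then violates the inequality.
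\end{proof}

Let $R=\bigoplus_jR_j$ be the homogeneous coordinate ring of $\varphi(Z)$, so that $R_j\subset H^0(Z,j\ell L|_Z)$. Fix a large integer $k$, and a subspace $V\subset H^0(Y,k\ell L)$ that restricts isomorphically onto $R_k$. Put $N=\dim V$. A \emph{basis} will mean an ordered basis $s=(s_1,\dots,s_N)$ of $V$.

\begin{lemma}\label{realizable}
Let $a_1,\dots,a_N\ge0$ and $\alpha>0$ be rational. For a basis $s$ and a point $p\in Z^\circ$, the following are equivalent.
\begin{enumerate}
\item There is $v\in\Val_p$ with $A(v)\le\alpha$ and $v(s_i)\ge a_i$ for all $i$.
\item We have $\sum c_ia_i\le\alpha$ for all real $c_i\ge0$ such that $(Y,\Delta+\sum c_i\dv s_i)$ is lc at $p$.
\end{enumerate}
Moreover, the set $C(a,\alpha)$ of points $p$ at which (i) holds for some basis is closed in $Z^\circ$.
\end{lemma}

\begin{proof}
We may assume that $a_1\ge\dots\ge a_N$ and $a_1>0$. Choose a positive integer $\nu$ such that $\nu/a_i\in\Z$ whenever $a_i>0$. Let $\fa$ be the ideal generated locally by the corresponding powers $s_i^{\nu/a_i}$. Consider a third condition:
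\begin{enumerate}
\item[(iii)] $(Y,\Delta+c\cdot\fa)$ is not lc at $p$ for any $c>\alpha/\nu$.
\end{enumerate}

Lemma \ref{inversion} shows that (i) implies (ii).

Suppose that (iii) fails. Then there is a rational $c'>\alpha/\nu$ such that $(Y,(1-\epsilon)\Delta+c'\cdot\fa)$ is klt at $p$ for all small $\epsilon>0$. A sum of ideals in a local ring is the unit ideal only if one summand is. By the summation formula, there are $\lambda_i\ge0$ with sum $c'$ such that
\[
\Big(Y,\ (1-\epsilon)\Delta+\sum_{a_i>0}\lambda_i\frac{\nu}{a_i}\dv s_i\Big)
\]
is klt at $p$. Let $\epsilon\to0$ along a sequence for which the $\lambda_i$ converge. The limit pair is lc at $p$, and it violates (ii) because $\nu c'>\alpha$. So (ii) implies (iii).

Suppose that (iii) holds. Lemma \ref{inversion} involves only finitely many prime divisors on $E$. One of them, say $F$, therefore has $\ord_F\in\Val_p$ and $0<A(\ord_F)\le(\alpha/\nu)\ord_F(\fa)$. Rescaling $\ord_F$ so that it takes the value $\nu$ on $\fa$ gives (i).

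Finally, replace each $s_i^{\nu/a_i}$ by the ideal $(s_1,\dots,s_i)^{\nu/a_i}$. As the $a_i$ decrease, this changes no value $v(\fa)$. So (iii) depends only on $p$ and on the flag defined by $s$. By semicontinuity, it defines a closed subset of the product of $Z^\circ$ with the flag variety of $V$. The projection of this subset to $Z^\circ$ is closed and equals $C(a,\alpha)$.
\end{proof}

\subsection{The minimizer}
Put $\kappa=k\ell/t$. Following \cite{OAI}, for a basis $s$ and a valuation $v$ we consider
\[
\Phi(s,v)=A(v)+\log\sum_{i=1}^Ne^{-v(s_i)/\kappa}.
\]
Let $\mu(p)$ be the infimum of $\Phi(s,v)$ over all bases $s$ and all $v\in\Val_p$. Since $R_k$ has no base point, some $s_i$ has $v(s_i)=0$. Together with the trivial valuation, this gives
\begin{equation}\label{coercive}
\Phi(s,v)\ge A(v),\qquad\mu(p)\le\log N.
\end{equation}

\begin{lemma}\label{minimizer}
There are a basis $s$ and $v\in\Val_x$ with $\Phi(s,v)=\mu(x)$, such that $v$ is monomial for the normal crossing divisor induced on $E$ by a log resolution of $\Delta+\sum\dv s_i$. If $W$ is the center of $v$ on $Z$, then $\mu(p)=\mu(x)$ for very general $p\in W$.
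\end{lemma}

\begin{proof}
For each basis $s$ choose such a log resolution. Let $F_j$ be the components of its normal crossing divisor other than $E$, and let $A_j$ be their log discrepancies for $(Y,\Delta)$. The bases form an algebraic variety. By resolving over generic points and using noetherian induction, we can make the choices so that only finitely many collections of numbers $(A_j,\ord_{F_j}(s_i))_{i,j}$ occur.

Given $v\in\Val_x$, consider its retraction, the monomial valuation with weights $t_j=v(F_j|_E)$. It has the same values on the $s_i$ and no larger log discrepancy, and its center contains that of $v$. So $\mu(x)$ is the infimum of finitely many continuous functions
\[
\sum_{j\in J}t_jA_j+\log\sum_i\exp\Big(-\frac1\kappa\sum_{j\in J}t_j\ord_{F_j}(s_i)\Big),\qquad(t_j)\in\R_{\ge0}^J.
\]
Here $J$ runs over the sets for which $E\cap\bigcap_{j\in J}F_j$ meets the fiber over $x$. We have $A_j>0$ for $j\in J$. By \eqref{coercive} these functions tend to infinity with $(t_j)$, so the infimum is attained.

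For $p\in W\cap Z^\circ$ we have $v\in\Val_p$, and so $\mu(p)\le\mu(x)$. If $\mu(p)<\mu(x)$, then $p\in C(a,\alpha)$ for some rational data with $\alpha+\log\sum e^{-a_i/\kappa}<\mu(x)$. There are countably many such sets. Each is closed in $Z^\circ$, and none contains the point $x\in W$. A very general point of $W$ avoids them all.
\end{proof}

We keep $s$, $v$ and $W$ as in Lemma \ref{minimizer}. They depend on $k$.

\begin{lemma}\label{newcenter}
If $v$ is nontrivial, there is an effective $\Theta\sim_\Q tL$ such that $(Y,\Delta+\Theta)$ is lc at $x$ and $W$ is one of its lc centers.
\end{lemma}

\begin{proof}
Put
\[
\omega_i=\frac{e^{-v(s_i)/\kappa}}{\sum_je^{-v(s_j)/\kappa}},\qquad\Theta=\frac1\kappa\sum_i\omega_i\dv s_i.
\]
Let $u\in\Val_x$ and $\epsilon>0$. Take rational numbers $\alpha>A(v)+\epsilon A(u)$ and $0\le a_i\le v(s_i)+\epsilon u(s_i)$. By Lemma \ref{inversion}, they satisfy condition (ii) of Lemma \ref{realizable} at $x$. Hence they satisfy (i). Letting them approach their bounds, we find
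\[
\mu(x)\le A(v)+\epsilon A(u)+\log\sum_ie^{-(v(s_i)+\epsilon u(s_i))/\kappa}.
\]
Equality holds at $\epsilon=0$. Differentiating there gives $u(\Theta)\le A(u)$. So $(Y,\Delta+\Theta)$ is lc at $x$.

The function $c\mapsto\Phi(s,cv)$ has a minimum at $c=1$, which gives $v(\Theta)=A(v)$. It follows that every $F_j$ with $t_j>0$ has log discrepancy zero for $(Y,\Delta+\Theta)$. The variety $W$ is the image of a component of the intersection of $E$ with these divisors, so it is an lc center.

The properties just used are that $\omega_i\ge0$, that $\sum\omega_i=1$, that the pair is lc at $x$, and that these $F_j$ have log discrepancy zero. They are finitely many linear conditions on $(\omega_i)$ with rational coefficients. We may therefore replace $(\omega_i)$ by a rational solution. Then $\Theta\sim_\Q(k\ell/\kappa)L=tL$.
\end{proof}

\subsection{The degree of the new center}
It remains to bound the degree of $W$. We need a growth estimate that is uniform over all ideals of $R$. It is a variant of Macaulay's bound.

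\begin{lemma}\label{growth}
There is a constant $C$, depending only on $R$, such that for every homogeneous ideal $I\subset R$ and all $1\le j\le k$,
\[
\dim(R/I)_{k+j}\le(1+j/k)^d\dim(R/I)_k+Ck^{d-1}.
\]
\end{lemma}

\begin{proof}
First let $S=\C[x_0,\dots,x_d]$ and let $J\subset S$ be a monomial ideal. Write $h(m)=\dim(S/J)_m$. Count the pairs $(x^u,i)$ with $x^u\notin J$ of degree $m+1$, giving each pair the weight $u_i$. Since $x^u/x_i\notin J$ whenever $u_i>0$, we get
\[
(m+1)\,h(m+1)\le(m+d+1)\,h(m).
\]
So $h(m)/\binom{m+d}d$ is nonincreasing, and $h(m+j)\le(1+j/m)^dh(m)$.

Now take a Noether normalization $S\subset R$ by linear forms, and a graded free $S$-submodule $F\subset R$ of full rank. Then $\dim(R/F)_m=O(m^{d-1})$. Up to this error, $R/I$ and $F/(F\cap I)$ have the same Hilbert function. Passing to an initial submodule, the latter is the Hilbert function of a direct sum of monomial quotients of $S$. The number of summands and their degree shifts depend only on $F$. The shifts change the factor $(1+j/k)^d$ by $O(1/k)$, and the lemma follows.
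\end{proof}

\begin{lemma}\label{smalldegree}
If $k$ is sufficiently large and $w=\dim W\ge1$, then $t^wL^w\cdot W<(11d)^w$.
\end{lemma}

\begin{proof}
All error terms below refer to $k\to\infty$ and are independent of $s$, $v$ and $W$. For $\lambda\ge0$ put
\[
M_j^\lambda=\frac{\{f\in R_j\mid v(f)\ge\lambda\}}{\{f\in R_j\mid v(f)>\lambda\}},\qquad P_j=\sum_\lambda e^{-\lambda/\kappa}\dim M_j^\lambda.
\]
The ring $\bigoplus M_j^\lambda$ is a domain. Its subring $M^0=\bigoplus_jM_j^0$ is the homogeneous coordinate ring of $\varphi(W)$. For each $\lambda$, the number of $s_i$ with $v(s_i)>\lambda$ is at most $\dim\{f\in R_k\mid v(f)>\lambda\}$. Therefore
\begin{equation}\label{Plower}
\mu(x)\ge A(v)+\log P_k.
\end{equation}

\emph{Step 1: the growth of $P_j$.} Let $I_\lambda\subset R$ be the ideal spanned by the homogeneous $f$ with $v(f)>\lambda$. Then
\[
P_j=\frac1\kappa\int_0^\infty e^{-\lambda/\kappa}\dim(R/I_\lambda)_j\,d\lambda.
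\]
By Lemma \ref{growth}, $P_{k+j}\le(1+j/k)^dP_k+Ck^{d-1}$ for $1\le j\le k$.

We check that the last term is negligible. Work on the model $E$ fixed before the choice of $k$. For $0\ne f\in R_i$, the divisor of $f$ on $E$ has degree $O(i)$, hence multiplicity $O(i)$ at every point. So $v(f)$ is at most $O(i)$ times the log discrepancy of $v$ for $(E,0)$. Over $Z^\circ$, the divisor $B_E$ has normal crossings and coefficients less than one, so that log discrepancy is $O(A(v))$. By \eqref{coercive}, $A(v)=O(\log k)$. Thus $v(f)=O(i\log k)$.

Take $i=\lfloor k/(\log k)^2\rfloor$ and $f_0\in R_1$ with $v(f_0)=0$. For large $k$, every nonzero element of $f_0^{k-i}R_i$ has value at most $\kappa$. Hence $P_k\ge e^{-1}\dim R_i$, and $k^{d-1}=o(P_k)$. From now on let $j=\lfloor kw/d\rfloor$. We conclude that
\begin{equation}\label{Pgrowth}
P_{k+j}\le(e^w+o(1))\,P_k.
\end{equation}

\emph{Step 2: vanishing at a general point of $W$.} For each of the finitely many $\lambda$ with $M_k^\lambda\ne0$, choose a maximal family $\xi_1,\dots,\xi_{\rho_\lambda}\in M_k^\lambda$ that is linearly independent over $M^0$. Then
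\begin{equation}\label{rank}
\dim M_{k+j}^\lambda\ge\rho_\lambda\dim M_j^0.
\end{equation}
Every $\xi\in M_k^\lambda$ can be written uniquely as $\sum_lc_l(\xi)\xi_l$ with $c_l(\xi)\in\C(W)$.

Let $T\subset E$ be the center of $v$ on the resolution of Lemma \ref{minimizer}. Choose a very general point $q\in T$, with image $p\in W\cap Z^\circ$. We may assume the following: $\mu(p)=\mu(x)$; the variety $W$ is smooth at $p$; the map $T\to W$ is smooth at $q$; all functions $c_l(\xi)$ are regular at $p$; and the only components of the normal crossing divisor through $q$ are those containing $T$.

Put $b=\lceil2w\kappa\rceil$. Let $N^\lambda\subset M_k^\lambda$ be the subspace on which all $c_l(\xi)$ vanish to order at least $b$ at $p$. Its codimension is at most $\rho_\lambda\binom{b+w-1}w$. By \eqref{rank},
\begin{equation}\label{Qupper}
Q:=\sum_\lambda e^{-\lambda/\kappa}\dim(M_k^\lambda/N^\lambda)\le\binom{b+w-1}w\frac{P_{k+j}}{\dim M_j^0}.
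\end{equation}

\emph{Step 3: variation along $W$.} Let $y_1,\dots,y_r$ be local equations at $q$ of the components of the normal crossing divisor on $E$. The valuation $v$ is monomial in the $y_i$, with positive weights; we allow $r=0$. Choose $z_1,\dots,z_w\in\OO_{Z,p}$ that restrict to local coordinates on $W$ centered at $p$. Then $(y,z)$ is part of a coordinate system on $E$ at $q$. For $\eta>0$, let $v_\eta$ be the monomial valuation with the same weights on the $y_i$ and with weight $\eta$ on each $z_i$. We have
\[
v_\eta\in\Val_p,\qquad A(v_\eta)=A(v)+w\eta,\qquad v_\eta\ge v\ \text{ on }\OO_{E,q}.
\]

Suppose that $f\in R_k$ represents an element $\xi\in N^\lambda$. Let $f_l\in R_k$ represent $\xi_l$, and lift $c_l(\xi)$ to $\tilde c_l\in\OO_{Z,p}$. After trivializing $L$ near $p$, we have
\[
f=\sum_l\tilde c_lf_l+f',\qquad f'\in\OO_{Z,p},\quad v(f')>\lambda.
\]
Each $\tilde c_l$ lies in the ideal $(z)^b+(y)$ of $\OO_{E,q}$. Hence $v_\eta(f)\ge\lambda+b\eta$ for all small $\eta$.

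For each $\lambda$, choose a basis of $M_k^\lambda$ that contains a basis of $N^\lambda$. Lift all these elements to a basis $s'$ of $V\cong R_k$. By \eqref{Plower} and the equality $\mu(p)=\mu(x)$, for small $\eta>0$ we have
\[
A(v)+\log P_k\le\Phi(s',v_\eta)\le A(v)+w\eta+\log\big(Q+(P_k-Q)e^{-b\eta/\kappa}\big).
\]
The outer terms agree at $\eta=0$. Differentiating gives $w\ge(b/\kappa)(1-Q/P_k)$. As $b\ge2w\kappa$, we get $Q\ge P_k/2$. Now \eqref{Pgrowth} and \eqref{Qupper} yield
\begin{equation}\label{hilbertupper}
\dim M_j^0\le(2+o(1))\,e^w\,\frac{(2w\kappa)^w}{w!}.
\end{equation}

\emph{Step 4: comparison with the degree.} Suppose that $t^wL^w\cdot W\ge(11d)^w$. Since $W$ meets $U$, the variety $\varphi(W)$ has dimension $w$ and degree at least $\delta=\lceil(11d\ell/t)^w\rceil$. A general linear projection maps it birationally onto a hypersurface of the same degree in $\PP^{w+1}$. The Hilbert function of a hypersurface is nondecreasing in its degree, so
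\[
\dim M_j^0\ge\binom{j+w+1}{w+1}-\binom{j-\delta+w+1}{w+1}=(1+o(1))\,\delta\,\frac{(kw/d)^w}{w!}.
\]
Comparing with \eqref{hilbertupper}, and recalling that $\kappa=k\ell/t$, we obtain $11^w\le(2+o(1))(2e)^w$. This is false for large $k$, because $2(2e)^w\le(4e)^w<11^w$ and $w\le d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{halving}]
Take $k$ large. By Lemma \ref{smalldegree} and the hypothesis on $t$, the center $W$ has dimension at most $d/2$. In particular $W\ne Z$, so $v$ is nontrivial. Lemma \ref{newcenter} provides $\Theta$.
\end{proof}

\section{Effective global generation and birationality}

We now iterate Proposition \ref{halving} to obtain a numerical criterion, and apply it with the estimates of Theorem \ref{volume}.

\begin{theorem}\label{criterion}
Let $(Y,U,L)$ satisfy \eqref{star}, with $\dim Y=n$, and let $x,y\in U$ be distinct. Let $\theta$ be a positive nondecreasing function such that
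\[
(L^w\cdot W)^{1/w}\ge w/\theta(w)
\]
for every subvariety $W\subset Y$ of dimension $w\ge2$ through $x$ or $y$. If $m$ is an integer with
\[
m>22+44\sum_{i\ge0,\ 2^{i+1}\le n}\theta(n/2^i),
\]
then $|K_Y+mL|$ is free at $x$ and $y$ and separates them.
\end{theorem}

\begin{proof}
Let $2S$ be the right-hand side of the last inequality. We first prove the following claim. \emph{Let $z\in\{x,y\}$ and $0<\epsilon<1$, and let $\Delta_0\sim_\Q c_0L$ be effective and klt at $z$. Then there is $\Delta\ge(1-\epsilon)\Delta_0$, with $\Delta\sim_\Q cL$ and $c\le c_0+S+\epsilon$, such that $z$ is an isolated point of the non-klt locus of $(Y,\Delta)$.}

The divisor $\Delta_0$ is simple at $z$ with center $Y$. Suppose that we have a divisor that is simple at $z$, with a center of dimension $d\ge1$. If $d\ge2$, then $11d\,\theta(w)/w<22\,\theta(d)$ for all integers $w$ with $d/2<w\le d$. So Proposition \ref{halving} applies with a rational $t\le22\,\theta(d)$. If $d=1$, it applies with $t=11$, since $L$ has positive integral degree on the center. By Lemma \ref{tiebreak}, an arbitrarily small perturbation makes the new divisor simple at $z$, with a center of dimension at most $d/2$. After $i$ steps the dimension is at most $n/2^i$. So we reach the center $\{z\}$, and the numbers $t$ add up to at most $S$. This proves the claim.

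Suppose that $\Delta\sim_\Q cL$ with $c<m$, and that $z$ is an isolated point of its non-klt locus. Since $L$ is nef and big, Nadel's theorem gives $H^1(Y,\OO(K_Y+mL)\otimes\mathcal J(\Delta))=0$. Hence some section of $K_Y+mL$ is nonzero at $z$ and vanishes at all other non-klt points. The claim with $\Delta_0=0$ therefore gives freeness at $x$ and at $y$.

Let $\Delta_1$ be the divisor obtained in this way for $z=x$. If it is not klt at $y$, we get a section that vanishes at $y$ and not at $x$. Otherwise, for small rational $\eta>0$, the divisor $\Delta_0=(1+\eta)\Delta_1$ is klt at $y$ and not lc at $x$. Apply the claim to $\Delta_0$ and $z=y$, with $\epsilon$ so small that $(1-\epsilon)\Delta_0$ is still not lc at $x$. Since $m>2S$, the small parameters can be chosen so that the resulting divisor has $c<m$. We then get a section that vanishes at $x$ and not at $y$.
\end{proof}

We return to $X=\Gamma\backslash\Omega$. We apply Theorem \ref{criterion} to $(Y,U)=(\Xb,X)$, with $m-1$ in place of $m$, and use the inequality $w!\ge(w/e)^w$.

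\begin{theorem}\label{allpoints}
If $m\ge500\log_2(2n)$, then $S_m(\Gamma)$ has no base point on $X$ and separates any two points of $X$.
\end{theorem}

\begin{proof}
By Theorem \ref{volume}(i), we can take $\theta=4e$. The sum in Theorem \ref{criterion} has $\lfloor\log_2n\rfloor$ terms, and $22+176e\log_2n<m-1$ because $176e<500$.
\end{proof}

\begin{corollary}\label{ball}
If $\Omega$ is a ball and $m\ge250$, then $S_m(\Gamma)$ has no base point on $X$ and separates any two points of $X$.
\end{corollary}

\begin{proof}
For $2\le w\le n$ we have $n^{1/w}=w^{1/w}(n/w)^{1/w}\le\frac32\sqrt{n/w}$. Theorem \ref{volume}(iii) then gives
\[
\vol(W)^{1/w}\ge n^{1-1/w}\ge\tfrac23\sqrt{nw}.
\]
So Theorem \ref{criterion} applies with $\theta(w)=\frac32\sqrt{w/n}$. It remains to note that $22+66/(1-2^{-1/2})<248$.
\end{proof}

\begin{theorem}\label{birational}
If $\Gamma$ is irreducible and $m\ge18000$, then the rational map $\psi$ defined by $S_m(\Gamma)$ is birational onto its image. If $\Omega$ is not a ball, then $\psi$ is defined and injective on the set of Hodge generic points.
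\end{theorem}

\begin{proof}
By Corollary \ref{ball} we may assume that $\Omega$ is not a ball. Every subvariety through a Hodge generic point is Hodge generic. By Theorem \ref{volume}(ii), Theorem \ref{criterion} applies to any two Hodge generic points, with $\theta(w)=8e\,(w/n)^{1/12}$. Since
\[
22+\frac{44\cdot8e}{1-2^{-1/12}}<17100,
\]
the second assertion follows.

The points that are not Hodge generic form a countable union of proper subvarieties. A positive-dimensional subvariety through a Hodge generic point therefore contains other such points. So the fiber of $\psi$ at a Hodge generic point has dimension zero there, and $\psi$ is generically finite. A very general point of the image then has only Hodge generic preimages. Hence $\psi$ has degree one.
\end{proof}

\begin{corollary}\label{classical}
Let $N\ge3$ and $m\ge18000$. At full level $N$, the ratios of Hilbert cusp forms of parallel weight $2m$ generate the field of Hilbert modular functions, for every totally real field. The ratios of Siegel cusp forms of degree $g$ and weight $m(g+1)$ generate the field of Siegel modular functions, for every $g$.
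\end{corollary}

\begin{proof}
In both cases, the image in $G$ of the principal congruence subgroup of level $N\ge3$ is neat, arithmetic and irreducible. The Jacobian determinant is the automorphy factor of parallel weight $2$ in the first case and of weight $g+1$ in the second. The corollary follows from Theorem \ref{birational}.
\end{proof}

\end{document}
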